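\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,times,amssymb,amsmath}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\SDP}{\mathrm{SDP}}
\newcommand{\LB}{\mathrm{LB}}
\newcommand{\tphi}{\tilde\varphi}

\title{A Relaxation of 2-SUM that is Exact for Seriation\\ and has a poly(log log $n$) Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fogel, Jenatton, Bach and d'Aspremont showed that seriation and the 2-SUM problem are equivalent on a class of noiseless similarity matrices, and proposed convex relaxations for the noisy case. We give a semidefinite relaxation of polynomial size that covers both cases. It is exact on every permuted Robinson matrix, where the minimizers of 2-SUM are precisely the Robinson orderings. On an arbitrary nonnegative matrix it can be rounded, in randomized polynomial time, with a loss of $(\log\log n)^{O(1)}$. Earlier approximation ratios for 2-SUM were at least logarithmic. We also construct weighted trees on which the gap of the relaxation is $\Omega(\log\log n)$, so our bound is optimal for this relaxation up to the value of the exponent.
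\end{abstract}

\maketitle

\section{Introduction}

In the {\em seriation} problem, a symmetric nonnegative matrix $A$ records similarities between $n$ variables, and one looks for a linear order in which similar variables sit close together. Its usual optimization form is the 2-SUM problem
\begin{equation}\label{eq:2sum}
\OPT(A)=\min_{\pi}\ \sum_{i<j}A_{ij}\,(\pi(i)-\pi(j))^2,
\end{equation}
where $\pi$ ranges over permutations of $\{1,\ldots,n\}$. Noiseless data correspond to {\em pre-R} matrices, whose entries decrease away from the diagonal after a suitable reordering. For general $A$, problem~\eqref{eq:2sum} is NP-hard \cite{GP97}.

Atkins, Boman and Hendrickson \cite{ABH98} reorder pre-R matrices by a spectral algorithm. Fogel, Jenatton, Bach and d'Aspremont \cite[Prop.~2.11, 2.12]{FJBA13} proved that such a reordering solves~\eqref{eq:2sum} when $A$ is the circular square of a matrix with unimodal columns, and obtained the converse under a strictness assumption. Laurent and Seminaroti \cite{LS15} extended the first implication to all pre-R matrices and all monotone Toeplitz costs, and further solvable cases appear in \cite{CDW18}. These results require exact structure. For noisy data, the quadratic relaxations in \cite{FJBA13,LW14} are practical but come without an approximation ratio. Blum, Konjevod, Ravi and Vempala \cite{BKRV00} approximate the square root of~\eqref{eq:2sum} within $O(\log^{3/2}n)$, which means $O(\log^3n)$ for~\eqref{eq:2sum}. The appendix of \cite{FJBA13} states a ratio $O(\sqrt{\log n}\log\log n)$ for a min-max form of the square root, using results on minimum linear arrangement \cite{RR05,FL07,CHKR10}. It leaves open the search for relaxations that combine a nearly dimension independent ratio with good complexity. We know of no earlier ratio of order $o(\log n)$ for~\eqref{eq:2sum}.

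We make two contributions. The first is a single semidefinite program of size $O(n^4)$ whose value $\SDP(A)$ equals $\OPT(A)$ on every pre-R matrix and satisfies
\[
\SDP(A)\le \OPT(A)\le(\log\log n)^{O(1)}\,\SDP(A)
\]
with no structural assumption on $A$. The proof is a rounding algorithm. The second answers the natural next question, whether this loss can be made constant. It cannot, since some weighted trees have $\OPT(A)\ge c\log\log n\cdot\SDP(A)$. Our exponent in the upper bound is large, so the result is an asymptotic one. We do not determine the best exponent, and we do not know whether a different method approximates 2-SUM within a constant.

Section~\ref{s:ser} gives a counting identity that proves the equivalence of seriation and 2-SUM on all pre-R matrices. Section~\ref{s:relax} turns this identity into the relaxation and states the main theorem. Section~\ref{s:algos} describes and analyzes the rounding algorithm, and Section~\ref{s:lower} constructs the trees. Two probabilistic estimates are proved in the Appendix.

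\subsection*{Notation.} The letters $c,C$ denote positive absolute constants, which may change from line to line. For a random variable $Z$ we write $\|Z\|_p=(\E|Z|^p)^{1/p}$. Depending on the argument, $|\cdot|$ is cardinality, length or Euclidean norm. By the {\em maximal inequality} we mean that, for a finite measure $\nu$ on $\reals$, the union of the intervals $I$ with $\nu(I)>a|I|$ has length at most $2\nu(\reals)/a$. Running times count operations on real numbers and draws of uniform or Gaussian variables.

\section{Seriation, 2-SUM \& outer pairs}\label{s:ser}

We start with the noiseless case, which also tells us which constraints to put in the relaxation.

\begin{definition}{\bf (R-orderings)}
A permutation $\pi$ is an R-ordering of $A$ if $A_{il}\le\min\{A_{ij},A_{jl}\}$ whenever $\pi(i)<\pi(j)<\pi(l)$. The matrix $A$ is pre-R if it has an R-ordering.
\end{definition}

Let $\mathcal S$ be the family of subsets of $\{1,\ldots,n\}$ with two, three or four elements, and set $c_S=1,3,2$ respectively. The {\em outer pair} of $S$ under $\pi$ consists of its first and last elements. Define
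\[
\LB(A)=\sum_{S\in\mathcal S}c_S\min_{\{i,j\}\subset S}A_{ij}.
\]

\begin{proposition}\label{prop:exact}
Every permutation has cost at least $\LB(A)$ in~\eqref{eq:2sum}, with equality if and only if it is an R-ordering. Hence, if $A$ is pre-R, the minimizers of~\eqref{eq:2sum} are exactly its R-orderings.
\end{proposition}
\begin{proof}
If $|\pi(i)-\pi(j)|=d$, then $\{i,j\}$ is the outer pair of $\binom{d-1}{s-2}$ sets of size $s$. Since $d^2=1+3(d-1)+2\binom{d-1}{2}$, we have
\begin{equation}\label{eq:outer}
(\pi(i)-\pi(j))^2=\sum_{S\in\mathcal S\text{ with outer pair }\{i,j\}}c_S .
\end{equation}
The cost of $\pi$ is therefore the sum over $S$ of $c_S$ times the entry of $A$ at the outer pair of $S$. This is at least $\LB(A)$, with equality exactly when every outer pair carries a smallest entry of its set. For triples this is the definition of an R-ordering. The condition on quadruples follows by applying it twice.
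\end{proof}

The optimality of R-orderings is due to \cite{LS15}. The argument above also gives the converse, without the factorization and strictness assumptions of \cite{FJBA13}.

\section{Convex relaxation}\label{s:relax}

We relax the choice of an outer pair of $S$ to a probability vector $y_S$ on the pairs in $S$. For triples, these are the betweenness variables used for linear arrangement in \cite{CORST11}. As in \cite{BKRV00}, we also relax positions to vectors. This gives
\begin{equation}\label{eq:sdp}\tag{SDP}
\begin{array}{ll}
\mbox{minimize} & \sum_{i<j}A_{ij}\,|v_i-v_j|^2\\[2pt]
\mbox{subject to} & |v_i-v_j|^2\ge\sum_{S\supset\{i,j\}}c_S\,y_S(\{i,j\}),\quad i<j,\\[2pt]
& y_S\ge0,\ \ \sum_{\{i,j\}\subset S}y_S(\{i,j\})=1,\quad S\in\mathcal S,
\end{array}
\end{equation}
a semidefinite program in $y$ and in the Gram matrix of $v_1,\ldots,v_n\in\reals^n$.

\begin{theorem}\label{th:main}
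Let $n$ be sufficiently large.
\begin{enumerate}
\item[(i)] Every symmetric nonnegative $n\times n$ matrix satisfies $\LB(A)\le\SDP(A)\le\OPT(A)$. All three values are equal when $A$ is pre-R.
\item[(ii)] For every such matrix, a randomized algorithm running in expected polynomial time returns a permutation of expected cost $O((\log\log n)^{318})\,\SDP(A)$.
\item[(iii)] Some such matrix, supported on a tree, satisfies $\OPT(A)\ge c\log\log n\cdot\SDP(A)>0$.
\end{enumerate}
\end{theorem}

Part (i) is immediate. Permutations are feasible by~\eqref{eq:outer}. Multiplying the first constraint by $A_{ij}$ and summing shows that every feasible point costs at least $\LB(A)$. Proposition~\ref{prop:exact} gives the equality.

For the other two parts we need only a rough geometric description of the feasible set. Call a finite subset of $\reals^n$ {\em $C_0$-spread} if its points are at mutual distance at least $1$ and every ball of radius $r\ge1$ centered at one of them contains at most $C_0r$ of them.

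\begin{lemma}\label{lem:spread}
Feasible vectors of~\eqref{eq:sdp} form a $6$-spread set. Conversely, a $C_0$-spread set becomes feasible after scaling by $3C_0$.
\end{lemma}
\begin{proof}
Apply the bound $\LB$ to the indicator matrix of the pairs in a set of $m\ge2$ indices. This matrix is pre-R, so the squared distances within the set sum to at least $m^2(m^2-1)/12$. Its squared diameter is thus at least $m(m+1)/6$, which gives the first claim. Conversely, let $y_S$ select a farthest pair of $S$. For a pair at distance $d\ge 1$, the right-hand side of the constraint is at most $1+3C_0d+2(C_0d)^2\le(3C_0d)^2$.
\end{proof}

Part (ii) is now a consequence of the following statement, in which $A$ no longer appears.

\begin{proposition}\label{prop:round}
Given a $6$-spread set $V$ of $n$ points, one can sample in expected polynomial time a bijection $\pi:V\to\{1,\ldots,n\}$ such that
\[
\E(\pi(x)-\pi(x'))^2\le C(\log\log n)^{318}\,|x-x'|^2\quad\text{for all }x,x'\in V.
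\]
\end{proposition}

\section{Rounding algorithm}\label{s:algos}

A random projection of $V$ can create collisions at each of $\log n$ scales, and correcting every scale separately would stretch each pair $\log n$ times. We instead perturb a coordinate only where it is crowded and fix it for good elsewhere, in the spirit of the level cutting of Rao and Richa \cite{RR05}. The result is a series-parallel network, which we then pack into a line.

\subsection{Networks \& layouts}
Let $k=\lceil\log_2\log_2n\rceil$, which we assume large, and set
\[
K=2^k,\quad T=K^2,\quad \tau=T^2,\quad N=k^8,\quad\gamma=k^{-9},\quad\theta=k^{10},\quad\kappa=k^{12},\quad\delta=k^{-40}.
\]
We use without comment that fixed powers of $k$ are $o(K)$ and fixed powers of $T$ are $o(k^k)$.

\begin{definition}{\bf (Networks)}\label{def:net}
A {\em strand} is an interval carrying a piecewise constant mass density, at most $\delta$. It contains finitely many marked subintervals with disjoint interiors, its {\em beads}, on which the density equals $\delta$. The remaining intervals are its {\em links}. Each bead of length $b$ comes with at most $N$ strands of length $\kappa b$, of total mass $\delta b$. A {\em network} is a finite hierarchy of this kind under a root bead of mass at most $2n$, in which every other bead
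\begin{enumerate}
\item[(a)] has mass in $[\tau^{5j},\tau^{5j+1}]$ for an integer $j\ge1$, called its {\em level},
\item[(b)] lies at distance at least $\tau^{10}$ times its length from both ends of the strand that contains it.
\end{enumerate}
\end{definition}

There are at most $K$ levels, and by (b) they decrease strictly down the hierarchy. To {\em open} a bead is to replace it by its strands, joined in parallel between its endpoints. A {\em partial layout} opens some beads and maps the resulting graph continuously to $\reals$. The map must be piecewise linear and nondecreasing along strands. Its slope, called the {\em speed}, must be positive wherever there is mass. The {\em density} of a partial layout is the density of the image of the mass. A {\em layout} is a partial layout in which all beads are opened.

Proposition~\ref{prop:round} follows by combining the next two results, since $2\cdot92+134=318$.

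\begin{proposition}\label{prop:layout}
Every network has a random layout onto an interval, with density $1$, whose speed $s$ satisfies $\|s(e)\|_2\le Ck^{92}$ at almost every link point $e$.
\end{proposition}

\begin{proposition}\label{prop:reduce}
Suppose every network has a random layout with density $1$ and $\|s(e)\|_2\le\sigma$ almost everywhere, where $\sigma\ge1$. Then $V$ has a random ordering with $\E(\pi(x)-\pi(x'))^2\le C\sigma^2k^{134}|x-x'|^2$ for all $x,x'$.
\end{proposition}

\subsection{From points to networks}\label{ss:net}
Here we prove Proposition~\ref{prop:reduce}. A {\em chart} consists of a set $X\subset V$, a length $L\ge1$ and a locally Lipschitz function $\varphi:\reals^n\to\reals$ with $\varphi(X)\subset(0,L)$. We require that the image $\nu$ under $\varphi$ of the counting measure on $X$ satisfy
\begin{equation}\label{eq:proper}
\nu([0,r])\le\theta r/k,\qquad\nu([L-r,L])\le\theta r/k\qquad\text{for all }r>0.
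\end{equation}
The root chart has $X=V$, $L=2n$ and $\varphi\equiv n$. We process each chart in four steps, using fresh randomness, and the last step produces its children.

\subsubsection{Locating the crowded values}
Let $\Omega$ be the union of the open intervals $I\subset(0,L)$ with $|I|\ge1$ and $\nu(I)>\theta|I|$. By~\eqref{eq:proper}, such an interval lies in $[0,2r]$ if it meets $[0,r]$. The maximal inequality therefore gives
\begin{equation}\label{eq:omega}
|\Omega|\le2|X|/\theta,\qquad|\Omega\cap[0,r]|\le r/2,\qquad|\Omega\cap[L-r,L]|\le r/2 .
\end{equation}
By the definition of $\Omega$, and by~\eqref{eq:proper} at the two endpoints, we also have
\begin{equation}\label{eq:light}
\nu([t-r,t+r])\le3\theta r\qquad\text{for }t\in[0,L]\setminus\Omega,\ r\ge1 .
\end{equation}
Divide each component $(a,a+g)$ of $\Omega$ into its Whitney intervals, namely $[a+2^{-i-1}g,a+2^{-i}g]$ for $i\ge1$ and their mirror images. Write $W^*$ for the union of a Whitney interval $W$ and its two neighbors. Call $W$ {\em active} if $|W|\ge k^2$ and {\em large} if $|W|\ge T^{40}$. If $W$ is large, let $u_W$ be the largest power of $\tau^5=T^{10}$ not exceeding $|W|/T^{30}$. Otherwise let $u_W=1$. In both cases $|W|\le T^{40}u_W$.

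\subsubsection{Smoothing}
For each active $W$, take two independent Gaussian fields $\xi_W,h_W$ as in Lemma~\ref{lem:gauss}, with $s_0=\max\{1,|W|/T^{41}\}$ and $s_1=|W|/k$. Let $\bar\xi_W$ be $\xi_W$ clipped to $[-|W|/100,|W|/100]$. Let $\eta_W$ equal $1$ on $W$ and decrease linearly to $0$ at distance $|W|/4$ from $W$. Set
\[
\tphi=\varphi+\sum_{W\text{ active}}\eta_W(\varphi)\,\bar\xi_W .
\]
Then $\tphi=\varphi$ where $\varphi\notin\Omega$, and $|\tphi-\varphi|\le|W|/25$ where $\varphi\in W$. In particular a value moves at most to a neighboring Whitney interval.

\begin{lemma}\label{lem:smooth}
The fields can be resampled so that the following hold for every active $W$ and every interval $I\subset W^*$ of length $u_W$.
\begin{enumerate}
\item[(a)] At most $\theta k^3u_W$ points $x\in X$ have $\tphi(x)\in I$.
\item[(b)] If $W$ is large and $H$ is an interval of length $T^2u_W$, at most $k^5u_W$ of them have $h_W(x)\in H$.
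\end{enumerate}
Resampling multiplies the probability of any event that depends on $O(1)$ fields by at most a constant.
\end{lemma}
\begin{proof}
Fix $W$ and write $u=u_W$. Only the points whose value of $\varphi$ lies in the five Whitney intervals around $W$ matter, and by~\eqref{eq:light} there are at most $C\theta|W|$ of them. Inactive intervals contain at most $C\theta k^2$ of them, and none if $W$ is large. A given point is clipped, or has $|h_W|>|W|$, with probability at most $e^{-ck^2}$. So with probability $1-o(1)$ this happens to at most $u$ points, which we set aside.

Let $W'$ be an active interval among the five, and condition on all fields except $\xi_{W'}$. By Lemma~\ref{lem:gauss}, the number of unclipped points with $\varphi\in W'$ and $\tphi\in I$ has $k$-th moment norm at most $Cu(k^3+\theta k)$. It thus exceeds $C\theta k^2u$ with probability at most $k^{-k}$. A union bound over a grid of $O(T^{40})$ intervals $I$ gives (a) with probability $1-o(1)$.

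Now let $W$ be large. The same argument applied to $h_W$ shows that, with probability $1-o(1)$, each $H$ in a grid covering $[-|W|,|W|]$ receives at most $C\theta k^2T^2u\le|W|/k$ points. Condition on $h_W$ and repeat the previous paragraph with only these points. The moment bound becomes $Ck^3u$, and (b) follows with probability $1-o(1)$.

The failure event of $W$ depends on five consecutive pairs of fields, so it shares variables with at most eight other failure events. We use the following form of the local lemma \cite{MT10,HSS11}. Suppose finitely many events are determined by independent variables, and each has probability at most $1/30$ and shares variables with at most eight others. Then the Moser--Tardos algorithm finds an outcome avoiding all of them, after an expected number of resamplings at most linear in their number. Under its output distribution, an event sharing variables with $d$ of them has at most $(9/8)^d$ times its original probability.
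\end{proof}

\subsubsection{Cutting in series}
For large $W$ put $w_W=Tu_W$. Call $t$ {\em good for $W$} if, for all $r\le u_W$, at most $\theta k^4r$ points of $X$ have $|\tphi(x)-t|\le r$. In each component of $\Omega$ that has a large interval, we choose cuts from the center outwards. The first cut is uniform among the good points within $w_W$ to the right of the center, where $W$ is a central interval. From a cut in a large interval $W$, the next cut is uniform among the points that are good for $W$ and lie between $w_W$ and $2w_W$ further out. We proceed in both directions until we leave the large intervals. By Lemma~\ref{lem:smooth}(a) and the maximal inequality, at least half of each range is good. Note that $u_W$ never increases as we move outwards.

The interval between two consecutive cuts is a {\em window}. It inherits $u=u_W$, $w=w_W$ and $h=h_W$ from the step that created it. The rest of $[0,L]$ consists of intervals of length at least $1$, the {\em links} of the chart. By Lemma~\ref{lem:smooth}(a) and~\eqref{eq:light}, a unit interval in a link contains at most $C\theta k^3$ of the values $\tphi(x)$, $x\in X$.

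\subsubsection{Cutting in parallel}
Fix a window $B=[t_1,t_2]$ and let $X_B=\{x\in X:\tphi(x)\in B\}$, so $|X_B|\le3\theta k^3w$. Give $x\in X_B$ the weight $1/\max\{u,\mathrm{dist}(\tphi(x),\{t_1,t_2\})\}$, and divide the range of $h$ into slabs of length $Tw$. By Lemma~\ref{lem:smooth}, the total weight is at most $C\theta k^4$ and each slab has weight at most $Ck^6$. We can therefore gather the slabs into $p\le Ck^7$ consecutive runs, each of weight at most $2k^7$.

For $i<p$, choose a threshold $a_i$ in the middle third of the last slab of the $i$-th run. We choose it uniformly subject to one condition: every interval $H$ that contains $a_i-w$, $a_i$ or $a_i+w$ holds at most $100|X_B||H|/(Tw)$ of the values of $h$ on $X_B$. By the maximal inequality, at least half of the middle third qualifies. Set $a_0=-\infty$ and $a_p=+\infty$. The window has two kinds of children.
\begin{itemize}
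\item For $i\le p$, the $i$-th {\em group chart} has the set $\{x\in X_B:a_{i-1}-w<h(x)<a_i+w\}$, the function $\psi\circ\tphi$ and the length $\psi(t_2)$. Here $\psi(t_1)=0$, and $\psi$ has slope $k^6$ within distance $u$ of $\{t_1,t_2\}$ and slope $1/8$ elsewhere.
\item For $i<p$, two {\em seam charts} of length $w$ have the functions $h-a_i+w$ and $a_i+w-h$. Each has as its set the points of $X_B$ where its function lies in $(0,w)$.
\end{itemize}
Seam charts satisfy~\eqref{eq:proper} by the choice of $a_i$. For a group chart, consider the points with $\tphi$ within $r$ of $t_1$ or of $t_2$. If $r\le u$, there are at most $\theta k^4r$ at each end because the cuts are good, and $\psi$ stretches $r$ to $k^6r$. If $r\ge u$, there are at most $3k^7r$ because the group has weight at most $3k^7$, and $\psi$ shrinks $r$ by at most a factor $8$. So~\eqref{eq:proper} holds here too. All children have length in $[w/8,w]$, and the recursion has depth at most $K$.

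\subsubsection{The network and its coordinate}
Charts will become strands, and windows will become beads. Spread a unit mass for each $x\in X$ with $\tphi(x)$ in a link, uniformly over a unit interval of that link containing $\tphi(x)$. The mass of a chart is the total mass of its links and windows. The mass of a window is the total mass of its children plus $u$, the extra mass being spread over one additional strand without beads. The root bead has the root chart as its only strand.

\begin{lemma}\label{lem:network}
After a piecewise linear change of coordinate on each chart, with slope at most $Ck^{65}$ on links, this hierarchy is a network.
\end{lemma}
\begin{proof}
A window has at most $N$ strands, and the sets of its children have total size at most $(1+CN/T)|X_B|$. The extra masses in a chart add up to at most $|\Omega|/T\le|X|/T$. By induction, the mass of a chart lies between $|X|$ and $(1+CN/T)^K|X|\le2|X|$. So a window has mass between $u$ and $Ck^{13}w\le\tau u$, which is condition (a) of Definition~\ref{def:net}.

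Consider a chart of length $L$ in a bead of mass $m$. Then $L/T\le m\le Ck^{13}L$, including at the root. Define a new length element as mass divided by $\delta$, plus $\alpha$ times the old length element on links. Choose $\alpha$ so that the total length is $\kappa m/\delta$. Links cover at least half of $[0,L]$, so $1/(\delta T)\le\alpha\le Ck^{65}$. This gives the bound on the slope. A window created from $W$ has new length at most $\tau u_W/\delta$. By~\eqref{eq:omega}, links of old length at least $|W|/4$ separate it from each end. Its new distance to the ends is thus at least $|W|/(4\delta T)$, and (b) follows from $|W|\ge T^{30}u_W$.
\end{proof}

Every $z\in\reals^n$ {\em enters} the root chart. Suppose $z$ enters a chart. If $\tphi(z)$ is in a link, the corresponding point of the network is a {\em copy} of $z$. If it is in a window, $z$ enters those children whose defining condition on $h$ it satisfies. Ties at endpoints are broken arbitrarily.

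\begin{lemma}\label{lem:glue}
For every layout $\Psi$ of the network there is a locally Lipschitz $f:\reals^n\to\reals$ such that, for every $z$, $f(z)=\Psi(e)$ for some copy $e$ of $z$.
\end{lemma}
\begin{proof}
We define a function for each chart, from the bottom up. Where $\tphi$ is in a link, it is the value of $\Psi$ there. Where $\tphi\le0$ or $\tphi\ge L$, it is the value of $\Psi$ at the corresponding end. Where $\tphi$ is in a window $B$, it is
\[
f_B=\max_{i\le p}\ \min\{f_i,\ f^{\uparrow}_{i-1},\ f^{\downarrow}_i\}.
\]
Here $f_i$ comes from the $i$-th group chart, while $f_i^\uparrow$ and $f_i^\downarrow$ come from the seam charts of $h-a_i+w$ and $a_i+w-h$. The terms $f_0^\uparrow$ and $f_p^\downarrow$ are omitted.

All these functions take values in the image $[y_1,y_2]$ of the bead. If $h(z)\in[a_{i-1},a_i]$, then $z$ enters group $i$ and the $i$-th minimum equals $f_i(z)$. It follows that $f_B=y_1$ where $\tphi=t_1$ and $f_B=y_2$ where $\tphi=t_2$, so the definitions fit together. If another minimum is strictly larger, it exceeds $y_1$, so $z$ enters the corresponding group. That minimum is attained either by the group or by a seam value strictly between $y_1$ and $y_2$, and in the latter case $z$ enters the seam. So $f_B(z)$ always comes from a child that $z$ enters, and the claim follows by induction.
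\end{proof}

The next lemma is where the slope $1/8$ is used. It damps old perturbations, so that they do not accumulate over the $K$ generations. Fix $z$ and a unit vector $v$, and write $\partial g=\limsup_{\epsilon\to0}|g(z+\epsilon v)-g(z)|/|\epsilon|$.

\begin{lemma}\label{lem:grad}
The expected number of copies of $z$ is at most $2$. Moreover $\E\sum(\partial\tphi)^2\le Ck^4$, where the sum is over the charts that contain a copy of $z$.
\end{lemma}
\begin{proof}
Consider a chart entered by $z$, condition on its ancestors, and put $Y=\partial\varphi$. Let $\zeta$ be the sum of $\partial\xi_W+\partial h_W$ over the active intervals among the five Whitney intervals around $\varphi(z)$, with $\zeta=0$ if $\varphi(z)\notin\Omega$. Then $\partial\tphi\le2Y+\zeta$. Directional derivatives of the fields are Gaussian with variance $O(k)$. By Lemma~\ref{lem:smooth}, $\Prob(\zeta>t)\le Ce^{-ct^2/k}$, and so $\E\zeta^2\le Ck$ and $\E(\zeta-k^2)_+^2\le1/T$.

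Call the outcome exceptional if $\tphi(z)$ is within $u$ of an end of its window, or if $h(z)$ is within $w$ of a threshold. Given the fields, this has probability at most $CN/T$. Indeed each cut or threshold has conditional probability $O(1/T)$ of falling that close, and only $O(1)$ steps of the cutting can do so. If the outcome is not exceptional, $z$ enters at most one child, where the new value of $Y$ is at most $Y/4+\zeta/8$. If it is, $z$ enters at most three children, with new values at most $k^6(2Y+\zeta)$.

Hence the expected number of copies is at most $(1+CN/T)^K\le2$, and the expected number of charts entered is at most $CK$. Let $\Sigma_1$ and $\Sigma_2$ be the expected sums of $Y^2$ and $(Y-k^2)_+^2$ over all charts entered. Both are finite, and $Y=0$ at the root. Summing the bounds above gives
\[
\Sigma_1\le\Sigma_1/2+CkK,\qquad
\Sigma_2\le\Sigma_2/2+CK/T+CNk^{12}(\Sigma_1+kK)/T .
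\]
Thus $\Sigma_2\le1$. The claim follows from $\partial\tphi\le3k^2+2(Y-k^2)_++(\zeta-k^2)_+$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
Build the network, draw its layout $\Psi$, and let $f$ be given by Lemma~\ref{lem:glue}. On the segment from $x$ to $x'$, the function $f$ agrees at each point with one of finitely many Lipschitz functions, one for each link. Almost everywhere on the segment, its derivative is therefore at most $Ck^{65}s(e)\,\partial\tphi$ for some copy $e$. Null sets of link points are harmless, since $\partial\tphi=0$ almost everywhere on their preimage. Taking expectations first over $\Psi$, Lemma~\ref{lem:grad} and Cauchy--Schwarz give
\[
\E(f(x)-f(x'))^2\le C\sigma^2k^{134}|x-x'|^2 .
\]
For each $x\in V$, take a copy $e$ with $f(x)=\Psi(e)$. Independently for each $x$, let $Z_x$ be the image under $\Psi$ of a random point of the unit mass attached to this copy. Summing over copies gives $\E(Z_x-f(x))^2\le C\sigma^2k^{130}$. Let $\pi$ sort the $Z_x$. The layout has density $1$, so given $\Psi$ we have $\sum_x\Prob(Z_x\in I)\le|I|$ for every interval $I$. Given also $Z_x$ and $Z_{x'}$, at distance $d$, the number of other values between them has second moment at most $d^2+d$. The result follows because $|x-x'|\ge1$.
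\end{proof}

\subsection{Partial layouts}\label{ss:partial}
Packing a network cannot waste a constant fraction of the space in each generation, since there may be close to $K$ generations. We let one strand at a time fill all the available space, while the others cross at speed $1$ and so contribute little mass. The next lemma shows that this works outside a small set. A {\em piece} is a subinterval of a strand.

\begin{lemma}\label{lem:partial}
Let $J_0$ be an interval, and consider at most $N$ pieces of length $|J_0|$, from distinct strands of one bead, that meet only beads of length at most $|J_0|/\tau^9$. There is a random partial layout $\Psi$, drawn in two stages, that maps each piece onto $J_0$ with speed $\sigma\le2$ and has the following properties.
\begin{enumerate}
\item[(a)] The first stage determines the opened beads and a set $E\subset J_0$ that contains the images of the unopened beads. It satisfies $\E|E|\le|J_0|/T$.
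\item[(b)] Given the first stage, the density $\rho$ satisfies $\|\rho(y)\|_2\le\Lambda$ for almost every $y\in J_0$, and $\|\sigma(p)\rho(\Psi(p))\|_2\le\Lambda$ for almost every point $p$ of a link or an unopened bead. Here $\Lambda=CN\kappa$.
\end{enumerate}
Beads that are only partly contained in a piece are not opened.
\end{lemma}

If the pieces meet no bead, isometries will do. The rest of this subsection treats the other case.

\subsubsection{The first stage}
Put $\ell_j=\tau^{5j+3}$. A {\em live cell} of level $j$ is an interval $J$ with $\ell_j/2\le|J|\le3\ell_j$. It holds some {\em frozen} pieces, each mapped isometrically onto $J$, whose total density we call $F$. It also holds one piece that is still to be mapped onto $J$, its {\em carrier}, and a number called its {\em counter}. We maintain three invariants.
\begin{enumerate}
\item[(I1)] The total mass of these pieces is exactly $|J|$.
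\item[(I2)] All beads that meet them have level at most $j$.
\item[(I3)] $F$ averages at most $1/2$ on each subinterval of $J$ that shares an endpoint with $J$.
\end{enumerate}
Initially we freeze the given pieces and divide $J_0$ into cells of the highest level present. Each cell gets counter zero and a dummy carrier, which is a link of density $\delta$ whose mass is fixed by (I1). Dummy carriers are deleted at the end.

For a level $t$, we call the mass of a strand {\em $t$-stable} if it lies in links or in beads of level at most $t$. Let $g_t$ be the density of the $t$-stable mass plus, on each bead of level $t$, the density obtained by mapping the strands of that bead linearly onto it. For every piece $P$,
\begin{equation}\label{eq:gt}
g_t\le2N\kappa\delta,\qquad\int_Pg_t\le2\,(\text{$t$-stable mass of }P)+2\tau^{5t+1},
\end{equation}
where the last term accounts for the beads cut by the ends of $P$.

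We treat the levels in decreasing order. Step $j\ge1$ does the following in each live cell $J$, with $\lambda=\tau^{5j-1}=\tau\ell_{j-1}$. A cell that is {\em stopped} takes no further part in the first stage.

\smallskip
{\em 1. Test.} Let $G\ge F$ be the sum of $g_j$ over the frozen pieces, viewed on $J$. If the counter exceeds $1$, or if $\int_J(G-\gamma)_+>|J|/\tau^6$, map the carrier onto $J$ with constant density and stop $J$. Otherwise $G$ averages at most $2\gamma$ on every subinterval of length at least $\ell_{j-1}/2$.

\smallskip
{\em 2. Subdivide.} Cut $J$ into cells of level $j-1$, at points that lie in no interval where $F$ averages more than $1/4$. This is possible because, by the maximal inequality for $(G-\gamma)_+$, the forbidden points have measure $O(\ell_{j-1}/\tau)$. Gather consecutive cells into {\em blocks} of length between $\lambda$ and $3\lambda$.

\smallskip
{\em 3. Open.} Open every bead of level $j$ that lies entirely inside one of the pieces.

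For such a bead $B$ in a frozen piece, we say that its strands are {\em released}. Map them linearly onto the image of $B$, and let $R$ be the resulting measure on $J$, summed over all these beads. Then shift them by an independent uniform $U_B\in[0,\lambda]$. The shift is a translation at distance at least $2\lambda$ from the ends of the image of $B$. It fixes these ends and is linear on the two remaining intervals. After the shifts, the frozen and released mass in a block $Q$ is at most $6\gamma|Q|$.

In the carrier, the strands of an opened bead share a common coordinate. The opened carrier is thus an interval with total density at most $N\delta$. Draw a uniform $U\in[0,\lambda/4]$. For each block boundary $a$ inside $J$, cut the carrier so that the total mass to the left of $a$ equals $U$ plus the length of $J$ to the left of $a$. Each block $Q$ then receives carrier mass between $|Q|/2$ and $5|Q|/4$. Except in the first and last blocks, the total mass in $Q$ is exactly $|Q|$.

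Call $Q$ {\em regular} if it is at distance at least $\ell_j/\tau$ from the ends of $J$, at distance at least $3\lambda$ from the ends of all opened frozen beads, and its part of the carrier contains no end of a bead of level $j$. Regular blocks meet no unopened bead of level $j$, since those are confined to within $\ell_j/\tau$ of the ends of $J$. In an irregular block, map the part of the carrier with constant density and stop all cells.

\smallskip
{\em 4. Serialize.} Let $Q=[a,a']$ be regular. List its parts of released strands, followed by its parts of strands of the carrier, as $P_1,\ldots,P_r$. Each is longer than $|Q|$. Each opened frozen bead over $Q$ contributed $\delta$ to $F$, so $r\delta\le N(2\gamma+\delta)\le1/10$. Let $\bar F\le2\gamma$ be the density of the pieces that are still frozen, averaged over each new cell.

For $y\in Q$, let $M_i(y)$ be the mass of $P_1,\ldots,P_i$ without their last $a'-y$ units of length, plus the mass of the first $y-a$ units of $P_{i+1},\ldots,P_r$. Then $M_i$ is nondecreasing in $i$ and has slope at most $1/10$ in $y$. The equation
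\[
M_i(y)=\int_a^y(1-\bar F)
\]
therefore has a unique solution $y_i$, and $a=y_0\le y_1\le\cdots\le y_r=a'$. Also, $y_i-a$ is at most twice the mass of $P_1,\ldots,P_i$. Freeze the first $y_{i-1}-a$ units of $P_i$ on $[a,y_{i-1}]$ and its last $a'-y_i$ units on $[y_i,a']$. We call these its {\em tails}. By the equations for $y_{i-1}$ and $y_i$, the middle of $P_i$ has exactly the mass needed to fill $[y_{i-1},y_i]$ with density
\[
1-\bar F-(\text{density of the tails})\ \in[1/2,1].
\]
Place it in this way. Stop the cells that contain some $y_i$ in their interior. Every other cell becomes live, and its share of a middle becomes its carrier, to be placed again later. Invariants (I1) and (I2) hold by construction, and (I3) holds because $1/4+1/10\le1/2$.

The new carrier is {\em inherited} if it is a subinterval of the carrier of $J$, and not part of a newly opened strand. In that case the new counter is the old one plus $r_4(Q)$, where
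\[
r_d(Q)=\lambda^{-1}R(\{y:\mathrm{dist}(y,Q)\le d\lambda\})\le C\gamma,\qquad d=1,4 .
\]
Otherwise the counter is reset to zero.

\smallskip
After step $1$, the live cells meet no beads, and we place their carriers with constant density. We let $E$ be the union of the stopped cells. All speeds are at most $1$ at this point.

\subsubsection{Few cells are stopped}
Let $x$ be uniform in $J_0$ and independent of the construction. We show that $\Prob(x\in E)\le1/T$. Let $\mathcal G_j$ be generated by the steps before step $j$ and by the cell containing $x$ when step $j$ begins. Given $\mathcal G_j$, the point $x$ is uniform in that cell. We will apply Lemma~\ref{lem:khas} to this filtration, which grows as $j$ decreases.

\smallskip
{\em Irregular blocks and boundary cells.} At most $|J|/(\tau\lambda)$ beads are opened in $J$, so irregular blocks cover a fraction $O(1/\tau)$ of $J$. Serializing stops a fraction $O(r/\tau)$ of a block. Over all steps, these causes have probability at most $CK/(\delta\tau)=o(1/T)$.

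\smallskip
{\em The counter.} Fix a starting step $j_1$. For $j\le j_1$, let $\chi_j$ indicate that the cells containing $x$ are live and pass the test at steps $j_1,\ldots,j$, and that all of them after the first have inherited carriers. Let $\Phi_j\le2\gamma$ be $\chi_j$ times the average of $F$ on the cell $J\ni x$. Let $Z_j=\chi_j\,r_4(Q)$, where $Q$ is the block containing $x$.

A point of a released strand falls in a tail only if its shifted image is within $3\lambda/\kappa$ of a block boundary. This has probability $O(1/\kappa)$. In a cell with an inherited carrier, the only new frozen pieces are tails of released strands. Hence
\[
\E[\Phi_{j-1}\mid\mathcal G_j]\le\Phi_j-\chi_j\frac{R(J)}{2|J|},\qquad
\E[Z_j\mid\mathcal G_j]\le C\chi_j\frac{R(J)}{|J|}.
\]
So $\E[\sum_{i\le j}Z_i\mid\mathcal G_j]\le C\gamma$, and Lemma~\ref{lem:khas} gives $\Prob(\sum_jZ_j>1)\le2^{-c/\gamma}$. Summing over $j_1$, the counter stops $x$ with probability $o(1/T)$.

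\smallskip
{\em The density test.} Fix a step $t$ and put $M=4N^2\kappa\delta=4k^{-12}$. Frozen pieces do not move. So if $x$ is in a live cell at step $t$, then $G(x)$ is at most $M$, for the initial pieces, plus the values at $x$ of $g_t$ on the tails created at steps $j>t$.

Consider such a step $j$. Condition on $x$ and on the earlier steps, and let $Q=[a,a']$ be the block containing $x$. We may assume it is not the first or last block. A tail over $x$ passes through it either $x-a$ units after the cut that corresponds to $a$, or $a'-x$ units before the cut that corresponds to $a'$.

Let $B$ be an opened frozen bead that covers $Q$ with margin $3\lambda$, and let $Y_B\le M$ be the sum of $g_t$ at both of these points over the strands of $B$. The $Y_B$ are independent. Each cut is uniform in a range of length $\kappa\lambda$, so $\E Y_B$ is at most $2/(\kappa\lambda)$ times the integral of $g_t$ over the parts of these strands whose unshifted image is within $\lambda$ of $Q$.

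Define $Y_0\le M$ in the same way for the opened carrier, with one change. Outside the opened beads we count only the first point, and only if $x-a\le2\lambda r_1(Q)$. This is enough because such a part of the carrier is listed last, so it has only an initial tail, whose length is at most twice the released mass in $Q$. Given the $U_B$, each cut of the carrier has probability density at most $4N\delta/\lambda$. Let $\Gamma(Q)$ be the part of the opened carrier that is assigned to $Q$ for some value of the shifts. The shifts move a cut by at most $\lambda/2$ in mass, so $\Gamma(Q)$ is always assigned to $Q$ and its two neighbors.

Let $\mu'(Q)$ be the $t$-stable mass of the newly opened strands in all these ranges, and let $\mu''(Q)$ be the $t$-stable mass of the rest of $\Gamma(Q)$. Both are $O(\lambda)$. By~\eqref{eq:gt} and $N\delta\le1/\kappa$, the sum $\sum_B\E Y_B+\E[Y_0\mid(U_B)_B]$ is at most
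\[
\beta_j(x)=\frac{C\mu'(Q)}{\kappa\lambda}+\frac{C\mu''(Q)}{\kappa\lambda}\,
\mathbf 1\{\text{the new cell of $x$ starts within $2\lambda r_1(Q)$ of $a$}\}+\frac1\tau .
\]
Put $\beta_j=0$ where no block is formed, and on the first and last blocks. Then $\beta_j\le C/\kappa$. It does not depend on the shifts of step $j$, and it is constant on the new cells. We claim that for every outcome and every live cell $J$ of level $j$,
\begin{equation}\label{eq:carleson}
\sum_{t<i\le j}\int_J\beta_i\le C|J|/\kappa .
\end{equation}

The key point is that $t$-stable mass is not opened before step $t$. So the $t$-stable masses of the pieces of $J$, and of all strands opened in $J$ before step $t$, add up to at most $|J|$. A strand is new at only one step, and within a step the ranges have bounded overlap. This bounds the contribution of the first term of $\beta_i$. The second term contributes at most
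\[
\frac C\kappa\sum_i\sum_Q\mu''(Q)\,\big(r_1(Q)+1/\tau\big).
\]
Follow a point of $t$-stable mass. Once it leaves the carriers it cannot return to one before step $t$. The steps at which it lies in a carrier are thus consecutive, and the carriers are inherited from one such step to the next. At each of these steps it lies in $\Gamma(Q)$ for at most three blocks. Each of them has $r_1(Q)\le r_4(Q')$, where $Q'$ is the block to which the point is assigned. Since the counter is at most $1$ at the last of these steps, the values $r_4(Q')$ add up to at most $1+C\gamma$. Hence $\sum_i\sum_Q\mu''(Q)r_1(Q)\le C|J|$. The terms in $1/\tau$ contribute $O(K|J|/\tau)$, and~\eqref{eq:carleson} follows.

By~\eqref{eq:carleson} and Lemma~\ref{lem:khas}, $\sum_j\beta_j(x)\le Ck^2/\kappa$ except with probability $2^{-k^2}$. Let $Y^{(j)}=Y_0+\sum_BY_B$ be the total at step $j$. Since $e^s\le1+2s$ on $[0,1]$, the partial products of $\exp((Y^{(j)}-2\beta_j)/M)$ form a supermartingale for each fixed $x$. So $\sum_jY^{(j)}\le2\sum_j\beta_j+k^2M$ except with probability $e^{-k^2}$. Outside these two events,
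\[
G(x)\le M+Ck^2/\kappa+k^2M\le Ck^{-10}\le\gamma .
\]
Each step adds at most $1/10$ to $F$, so $G\le(1+N\kappa)F\le\tau$ always. By Markov's inequality, the density test stops $x$ at step $t$ with probability at most $2\tau^72^{-k^2}$. The sum over $t$ is $o(1/T)$, which proves part (a) of Lemma~\ref{lem:partial}.

\subsubsection{The second stage}
In each final cell, stopped or not, we divide the content into {\em bundles} that meet only at the ends of the cell. If the cell was stopped while serializing, the parts of $P_1,\ldots,P_r$ form one bundle and each older frozen piece forms another. Otherwise the carrier is one bundle and each frozen piece is another, each taken with its opened beads. Every bundle has density at most $2$. The total density is at most $2+2N\kappa F$, where $F$ is the frozen density of the last live cell containing the final cell. By (I3) and the choice of the subdivision points, it averages at most $2N\kappa$ on every subinterval that shares an endpoint with the final cell.

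On an interval, let $d(y)$ be the distance from $y$ to the nearer end, and define the random homeomorphism
\begin{equation}\label{eq:H}
H(y)=y+U\,d(y),\qquad U\text{ uniform in }[-1/2,1/2].
\end{equation}
In each final cell, compose each bundle with an independent copy of $H^{-1}$. Speeds at most double. At a fixed $y$, the new densities of the bundles are independent and at most $3$. Their means add up to at most $CN\kappa$, because $H(y)$ is uniform in an interval of length $d(y)$ that lies within $3d(y)/2$ of an end. This gives $\|\rho(y)\|_2\le CN\kappa$. For a point $p$ of positive speed, condition on the homeomorphism of its own bundle and apply the same bound to the others. This proves part (b) and completes the proof of Lemma~\ref{lem:partial}.\qed

\subsection{Complete layouts}
It remains to open the beads left over by Lemma~\ref{lem:partial}. We do so recursively. Each recursive call is compressed by a factor $\kappa$, and this keeps the losses of nested calls from adding up.

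\begin{proof}[Proof of Proposition~\ref{prop:layout}]
Let $C_1=C\kappa\Lambda$ with $C$ large enough, and let $C_2=2\Lambda C_1/\delta=O(k^{92})$. We show, by induction from the bottom of the hierarchy, that a bead of length $b$ has a random layout $\Psi$ onto $[0,b]$ whose density $D$ and speed $s$ satisfy
\begin{equation}\label{eq:ind}
\|D(y)\|_2\le C_1,\qquad\big\|s(e)\big(D(\Psi(e))+C_2\big)\big\|_2\le C_2+1
\end{equation}
for almost every $y$ and almost every link point $e$.

The strands of the bead are copies of $[0,\kappa b]$. Divide this interval into Whitney intervals $J_0$. By Definition~\ref{def:net}(b), Lemma~\ref{lem:partial} applies to each of them, and only finitely many meet a bead. Together these partial layouts form one partial layout onto $[0,\kappa b]$. Into each unopened bead, substitute an independent layout satisfying~\eqref{eq:ind}, and call the resulting density $\tilde D$. Finally, compose with an independent $H^{-1}$ from~\eqref{eq:H} on $[0,\kappa b]$, and divide by $\kappa$.

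Write $\tilde D(y)=\sum_i\rho_i(y)Z_i$, where the $\rho_i$ are the densities of the links and unopened beads over $y$. Here $Z_i=1$ for a link. For a bead, $Z_i$ is the density of its layout at the relevant point, divided by $\delta$. Given the partial layout, $\|Z_i\|_2\le C_1/\delta$, and beads occur only over $E$. Minkowski's inequality and Lemma~\ref{lem:partial} give
\[
\E\int_{J_0}\tilde D^2\le\Lambda^2|J_0|\Big(1+\frac{C_1^2}{\delta^2T}\Big)\le2\Lambda^2|J_0| .
\]
Now $D(y/\kappa)=\kappa H'(y)\tilde D(H(y))$. The point $H(y)$ is uniform in an interval of length $d(y)$, which is covered by $O(1)$ Whitney intervals of comparable length. This proves the first bound in~\eqref{eq:ind}.

For the second bound, condition on the first stage. If $e$ lies inside an unopened bead, condition also on the layout of that bead. Let $p$, $s'$ and $D'$ be the position, speed and density that this layout gives at $e$. If $e$ is in a link of the partial layout, set $p=e$ and $s'=1$, and let $D'\le\delta$ be the density of its strand at $e$. The product of speed and density is unchanged by a reparametrization of the line, so
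\[
s(e)\,D(\Psi(e))=s'\Big(D'+\sigma(p)\sum\nolimits_i\rho_iZ_i\Big),\qquad s(e)\le4s'/\kappa ,
\]
where the sum now omits the term that contains $e$. The remaining beads have layouts independent of the one we conditioned on. By Lemma~\ref{lem:partial}(b), the conditional $2$-norm of $s(e)(D(\Psi(e))+C_2)$ is at most
\[
s'\big(D'+\Lambda C_1/\delta+4C_2/\kappa\big)\le s'(D'+C_2).
\]
The right-hand side has $2$-norm at most $C_2+1$ in both cases, which completes the induction.

Finally, compose the layout of the root with $y\mapsto\int_0^yD$. The new layout has density $1$ and speed $s(e)D(\Psi(e))$.
\end{proof}

\subsection{Complexity}
Every window carries an extra mass of at least $1$, so the network has $O(n)$ beads. The Gaussian fields need only be sampled on $V$, and the resampling in Lemma~\ref{lem:smooth} takes expected polynomial time. Good cuts and thresholds are found by comparing pairs of values. Each bead starts at most one recursive call, and each call creates polynomially many cells. All maps are monotone and piecewise linear, and their numbers of breakpoints add under composition. The algorithm therefore runs in expected polynomial time. This completes the proofs of Proposition~\ref{prop:round} and Theorem~\ref{th:main}(ii).

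\section{Trees with a growing gap}\label{s:lower}

We now prove Theorem~\ref{th:main}(iii). As in the Cantor combs that Chung and Seymour \cite{CS89} used for bandwidth, many paths are forced to pass over the same place. For a sum of squares this must happen at a constant fraction of places, and we arrange that through a supercritical branching process.

\subsection{Construction}
Fix a large integer $p$, and put $q=2^{40p}$ and $H=4^{p+1}$. The {\em mass} $m(\cdot)$ of a rooted tree is its number of leaves. To {\em hang} a tree from a vertex is to join its root to that vertex by an edge, the {\em stem}, whose length is its mass. For a tree $\mathcal T$ of mass $b$ we define trees $\Phi_j(\mathcal T)$. Each has a {\em spine}, which is a path with edges of length $b$, rooted at its first vertex.
\begin{itemize}
\item The spine of $\Phi_0(\mathcal T)$ has $q$ vertices, and a copy of $\mathcal T$ hangs from each.
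\item For $j\ge1$, let $\mathcal T'$ be obtained by applying $\Phi_{j-1}$ to $\mathcal T$ four times, and let $b'$ be its mass. The spine of $\Phi_j(\mathcal T)$ has $qb'/b$ vertices. A copy of $\mathcal T$, called a {\em tooth}, hangs from each. In addition, a copy of $\mathcal T'$ hangs from every $(b'/b)$-th vertex.
\end{itemize}
Our tree is $\Phi_p$ applied to a single leaf. Its mass $n_0$ satisfies $\log\log n_0\le Cp$. A subtree produced by an application of $\Phi_j$ is an {\em object of type $j$}. An object of mass $m$ has at most $3m$ vertices, and each leaf lies in at most $H$ objects.

An object of type $j\ge1$ {\em calls} the objects produced by the four applications of $\Phi_{j-1}$ in its copies of $\mathcal T'$. Their total mass is twice its own. Define a random chain $O_p,\ldots,O_0$, where $O_p$ is the whole tree and $O_{j-1}$ is drawn among the objects called by $O_j$ with probability proportional to mass. Then $\Prob(O_j=O)=2^{j-p}m(O)/n_0$. Let $x$ be a uniform leaf of $O_0$.

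\begin{lemma}\label{lem:branch}
Given $O_j$, the leaf $x$ falls in any fixed fraction $\eta$ of the leaves of $O_j$ with probability at most $\sqrt{3\eta}$.
\end{lemma}
\begin{proof}
Let $W_j$ be the density of the law of $x$ with respect to the uniform law on the leaves of $O_j$. Under the uniform law, $W_j$ vanishes with probability $1/2$, and otherwise is half the sum of four independent copies of $W_{j-1}$. Since $W_0=1$ and $\E W_{j-1}=1$, we get $\E W_j^2=(\E W_{j-1}^2+3)/2\le3$. Now apply Cauchy--Schwarz.
\end{proof}

For a permutation $\pi$ and an edge $e=\{i,i'\}$ of length $\ell_e$, put $\mathcal C(e)=(\pi(i)-\pi(i'))^2/\ell_e$. Let $\mathcal E(O)$ be the sum of $\mathcal C(e)$ over the spine of $O$, divided by $m(O)$. We let $A$ be the matrix, supported on the edges of the tree, whose 2-SUM objective is
\begin{equation}\label{eq:cost}
\frac1{Hn_0}\sum_e\mathcal C(e)+\frac1p\sum_{j=1}^p\E\,\mathcal E(O_j).
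\end{equation}

\subsection{The two values}
We first bound the relaxation.

\begin{lemma}
$\SDP(A)\le C$.
\end{lemma}
\begin{proof}
Embed the tree with its edge lengths, giving each spine and each stem its own orthogonal direction. Consider a ball of radius $r\ge1$ around a vertex, and let $O$ be the smallest object of mass greater than $r$ that contains this vertex. If there is none, the tree has at most $3r$ vertices. Otherwise, the ball crosses no stem longer than $r$. It therefore contains only a stretch of the spine of $O$ of length $2r$, and trees of mass at most $r$ hanging from this stretch. These have at most $21r$ vertices in total. By Lemma~\ref{lem:spread}, a constant multiple of the embedding is feasible. At this point $\mathcal C(e)$ is replaced by $C\ell_e$. The total edge length is $O(Hn_0)$ and the spine of $O$ has length at most $m(O)$, so~\eqref{eq:cost} is $O(1)$.
\end{proof}

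\begin{lemma}
$\OPT(A)\ge cp$.
\end{lemma}
\begin{proof}
Suppose $\pi$ has cost at most $\epsilon p$, where $\epsilon$ is a small absolute constant. Call a leaf or a proper sub-object {\em wild} if the sum of $\mathcal C(e)$ over its stem and spine exceeds $q^{1/2}$ times its mass. The wild ones have total mass at most $pHn_0/q^{1/2}$. Call a leaf {\em tame} if it lies in none of them, and let $\omega(O)$ be the fraction of leaves of $O$ that are not tame. Then $\E\,\omega(O_j)\le pH^2/q^{1/2}\le q^{-1/4}$. By Cauchy--Schwarz and a geometric sum, a tame leaf of a hanging tree of mass $m$ is placed within $4q^{1/4}m$ of the vertex from which that tree hangs.

Put $\alpha=p/100$. Fix an object $O$ of type $j\ge1$, with mass $m$ and teeth of mass $b$, and write $\mathcal E=\mathcal E(O)$ and $\omega=\omega(O)$. Let $\Delta_i$ be the distance under $\pi$ between its spine vertices $i$ and $i+1$, so $\sum_i\Delta_i^2=bm\mathcal E$. Call edge $i$ {\em good} if
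\begin{itemize}
\item $\Delta$ averages at most $\alpha b$ on every run of consecutive spine edges containing edge $i$, and
\item on every run of consecutive spine vertices containing vertex $i$, at least half the leaves of the teeth are tame.
\end{itemize}
By the $\ell^2$ bound for the Hardy--Littlewood maximal function, the edges that fail the first condition have $\sum\Delta_i\le Cm\mathcal E/\alpha$. By the maximal inequality, at most $C\omega m/b$ edges fail the second, so these have $\sum\Delta_i\le Cm\sqrt{\omega\mathcal E}$.

Say that a leaf of $O$ is {\em covered} if its position lies between the positions of the ends of a good edge. Tame leaves of $O$ lie within $2q^{-3/4}m$ of the range of the spine, and positions are distinct integers. So the fraction of uncovered leaves is at most
\[
\eta(O)=C\big(\mathcal E/\alpha+\sqrt{\omega\mathcal E}+\omega+q^{-3/4}\big).
\]
The average of $\E\,\eta(O_j)$ over $j=1,\ldots,p$ is at most $C\epsilon+o(1)\le1/12$. By Lemma~\ref{lem:branch} and Jensen's inequality, there is an outcome in which $x$ is covered in $O_j$ for at least $p/2$ values of $j$.

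Let $s=m(O_0)$, and consider one such $O_j$, with teeth of mass $b$. By construction, $b$ divides $s$ and $qb\le s\le m(O_j)/(2q)$. Take $s/b$ consecutive spine vertices that include vertex $i$, where edge $i$ is good and covers $x$. They are placed within $\alpha s$ of $\pi(x)$. Their teeth contain at least $s/2$ tame leaves, and these are placed within $(\alpha+1)s$ of $\pi(x)$. The teeth of $O_j$ are disjoint from $O_{j-1}$, so different values of $j$ give different leaves. Hence $ps/4\le2(\alpha+1)s+1$, which is false for large $p$.
\end{proof}

For any large $n$, take the largest $p$ whose tree has at most $n$ vertices and add isolated vertices, embedded along a distant line. Then $p\ge c\log\log n$ and both lemmas still hold. This completes the proof of Theorem~\ref{th:main}.

\section{Appendix}

We prove here the two estimates used in Section~\ref{s:algos}.

\subsection{Gaussian fields \& occupation numbers}
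Let $\xi^{(r)}$ be independent centered Gaussian fields on $\reals^n$ with covariance $r^2\exp(-|z-z'|^2/(2r^2))$. They are smooth, and their derivatives in unit directions have variance $1$. Bounding moments through conditional variances is the method of local nondeterminism \cite{Ber73}. Feige \cite{Fei00} uses multiscale embeddings in a similar way for bandwidth.

\begin{lemma}\label{lem:gauss}
Let $1\le s_0\le s_1\le T^{41}s_0$, and let $\xi$ be the sum of $\xi^{(r)}$ over the $O(k)$ powers of two $r\in[s_0/2,s_1]$. Let $X$ be a subset of a $6$-spread set, and for $x\in X$ let $I_x$ be an interval of length $\ell\ge s_0$. Then $Z=|\{x\in X:\xi(x)\in I_x\}|$ satisfies $\|Z\|_k\le C\ell\,(k^3+|X|/s_1)$.
\end{lemma}
\begin{proof}
We first show that, given $\xi^{(r)}$ at up to $k$ points $x+ry_i$ with $|y_i|\ge k$, the variance of $\xi^{(r)}(x)$ is at least $r^2/e$. With independent standard Gaussians $g_\alpha$ indexed by multi-indices, we may write
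\[
\xi^{(r)}(x+ry)=re^{-|y|^2/2}\sum_\alpha g_\alpha\frac{y^\alpha}{\sqrt{\alpha!}},\qquad
P(y)=\prod_i\Big(1-\frac{y^Ty_i}{|y_i|^2}\Big)=\sum_\alpha p_\alpha\frac{y^\alpha}{\sqrt{\alpha!}} .
\]
The variable $\Gamma=\sum_\alpha p_\alpha g_\alpha$ has covariance $re^{-|y|^2/2}P(y)$ with $\xi^{(r)}(x+ry)$. So it is independent of the given values and has covariance $r$ with $\xi^{(r)}(x)$. In this basis, the squared norm of a product of $m$ linear forms is the permanent of their Gram matrix, which is at most $m!$ times the product of their squared norms. Hence $\E\Gamma^2\le\sum_m\binom km^2m!\,k^{-2m}\le e$, and the claim follows by Cauchy--Schwarz.

Now condition on $\xi$ at fewer than $k$ points of $X$, and let $d(x)$ be the distance from $x$ to these points. If $d(x)\ge ks_0$, the claim shows that $\xi(x)$ has conditional standard deviation at least $c\min\{d(x)/k,s_1\}$. At most $6k\varrho$ points have $d(x)\le\varrho$, for any $\varrho\ge1$. Summing over dyadic ranges of $d(x)$, the conditional probabilities of the events $\xi(x)\in I_x$ add up to at most
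\[
6k^2s_0+\sum_{x:\,ks_0\le d(x)\le ks_1}\frac{C\ell k}{d(x)}+\frac{C\ell|X|}{s_1}\le C\ell\,(k^3+|X|/s_1).
\]
Expanding $\E Z^k$ as a sum over $k$-tuples and applying this bound $k$ times proves the lemma.
\end{proof}

\subsection{Exponential tails}
The last lemma is the standard argument of Khas'minskii \cite{Kha59}.

\begin{lemma}\label{lem:khas}
Let $(\mathcal F_i)$ be a finite filtration, and let $Z_i\in[0,\beta]$ be $\mathcal F_{i+1}$-measurable with $\E[\sum_{l\ge i}Z_l\mid\mathcal F_i]\le\beta$ for all $i$. Then $\Prob(\sum_iZ_i>3\beta m)\le2^{-m}$ for every integer $m\ge0$.
\end{lemma}
\begin{proof}
From any stopping time, the remaining sum exceeds $2\beta$ with conditional probability at most $1/2$. The first time the partial sum does so is again a stopping time, and the partial sum is then at most $3\beta$. A total above $3\beta m$ requires this to happen $m$ times in a row.
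\end{proof}

\end{document}
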